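# Automorphic coefficients at polynomial values over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a power saving for sums of the coefficients of a cuspidal automorphic $L$-function over $\mathbf F_q(t)$ along the values of a separable polynomial. The rank and the degree are arbitrary, and $q$ is fixed and large. Shifted convolutions with any number of shifts and sums over shifted primes are included. The estimate comes from a vanishing theorem, valid in every characteristic, for the cohomology of a variety of ordered roots.

## Introduction

Let $\mathbf F_q$ be a finite field of characteristic $p$ with algebraic closure $k$, and let $M_n\subset\mathbf F_q[t]$ be the set of monic polynomials of degree $n$. Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbf Q}_\ell\cong\mathbf C$. Call a sheaf $V$ on $\mathbf A^1_{\mathbf F_q}$ *admissible* if it is the direct image of a lisse sheaf, pure of weight $0$, on a dense open subset. Call it *tame* if this lisse sheaf is tamely ramified at every point of $\mathbf P^1$. Define a multiplicative function $\lambda_V$, invariant under $\mathbf F_q^*$, by
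$$\sum_{e\ge0}\lambda_V(\varpi^e)u^e=\det(1-u\,\mathrm{Fr}_\varpi\mid V_\varpi)^{-1}\qquad(\varpi\text{ prime}).$$
By Lafforgue [La], a cuspidal automorphic representation $\pi$ of $GL_r$ over $\mathbf F_q(t)$ corresponds to an admissible sheaf $V_\pi$, and $\lambda_\pi:=\lambda_{V_\pi}$ gives the Dirichlet coefficients of $L(s,\pi)$. (Central characters will have finite order.) The constant sheaf of rank $r$ gives the $r$-fold divisor function.

Let $F_1,\dots,F_m\in\mathbf F_q[t][x]$ be primitive polynomials of positive degree in $x$. Assume that $F=\prod F_i$ is separable in $x$, and let $d=\deg_xF$. We study
$$S_n=\sum_{f\in M_n}\alpha_1(F_1(t,f))\cdots\alpha_m(F_m(t,f)).\tag{0.1}$$
Here $\alpha_1=\lambda_{V_1}$, and each other $\alpha_i$ is some $\lambda_{V_i}$, the Möbius function $\mu$, or the von Mangoldt function $\Lambda$. In the last two cases we set $V_i=\overline{\mathbf Q}_\ell$. The $V_i$ are admissible of rank at most $r$. The problem is to save a power of $q^n$ in (0.1) when $q$ is fixed and $n\to\infty$. To exclude main terms, we impose the following condition.

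(0.2) *For some irreducible component of the curve $\{F_1=0\}$ over $k$, the pull-back of $V_1$ to its generic point has no quotient of rank $1$.*

**Theorem 1.** *Assume* (0.2). *There is a constant $B$ such that, for all sufficiently large $n$,*
$$|S_n|\le B^n\,q^{(1-\frac1{41d})n}.$$
*It depends only on $d$ and on the pull-backs of the $V_i$ to $\mathbf A^1_k$. If the $V_i$ are tame, it depends only on $d$ and $r$.*

Hence $|S_n|\le q^{(1-1/(50d))n}$ once $q\ge B^{250d}$. With wild ramification this holds after any sufficiently large extension of the constant field. In the tame case the condition on $q$ involves neither the level nor the characteristic.

**Corollary.** *Given $d,r\ge2$, there is $q_0$ with the following property. Let $q\ge q_0$, and let $\pi=\pi_1,\pi_2,\dots,\pi_m$ be tame cuspidal representations of rank at most $r$, where $m\le d$ and $\pi$ has rank at least $2$.*

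(i) *Assume $\pi$ is not induced from a character of a constant field extension. Then, for distinct $h_i\in\mathbf F_q[t]$ and for $h\ne0$, the sums*
$$\sum_{f\in M_n}\lambda_{\pi_1}(f+h_1)\cdots\lambda_{\pi_m}(f+h_m),\qquad\sum_{f\in M_n}\Lambda(f)\lambda_\pi(f+h)$$
*are $O(q^{(1-1/(50d))n})$.*

(ii) *Assume $\pi$ has a Steinberg component. Then the same bound holds for $\sum_{f\in M_n}\lambda_\pi(F(t,f))$, for every primitive separable $F$ with $1\le\deg_xF\le d$.*

Over $\mathbf Z$, power savings are known for two shifts on $GL_2\times GL_2$, a problem going back to Selberg [Sel], and on $GL_3\times GL_2$ [Mu]. For $GL_2$ there are also results on quadratic polynomials [Bl], [TT] and on shifted primes [Pi]. Sieve methods give logarithmic savings, see [Ho]. As far as we know, no power saving has been proved for three fixed shifts of cusp forms, for irreducible cubic polynomials, or for $GL_3\times GL_3$, either over $\mathbf Z$ or over $\mathbf F_q[t]$ with $q$ fixed. The Corollary settles the function field problems for large $q$.

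Over $\mathbf F_q[t]$, sums of factorization functions in the limit $q\to\infty$ with $n$ fixed are governed by monodromy groups, see e.g. [En]. For fixed $q$, Sawin and Shusterman [SS1], [SS2] treated correlations and polynomial values of $\mu$, with applications to primes, when $q$ is a sufficiently high power of an odd prime. They use the expression of $\mu$ as a character of the discriminant.

Our proof is cohomological. For $n$ large and $f$ monic of degree $n$, the polynomial $F_i(t,f)$ has a degree $N_i$ and a leading coefficient $c_i$ which are independent of $f$. Let $I=I_1\sqcup\dots\sqcup I_m$ with $|I_i|=N_i$, and put $N=|I|$. Over $k$, set
$$Y=\Bigl\{(f,(t_j)_{j\in I})\Bigm|F_i(t,f)=c_i\prod_{j\in I_i}(t-t_j)\ \ (\forall i)\Bigr\},\qquad\mathcal V=\bigotimes_i\bigotimes_{j\in I_i}t_j^*V_i.$$
The scheme $Y$ is finite and flat over the space $\mathbf A^n$ of monic polynomials $f$.

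**Theorem 2.** *Assume* (0.2), *and let $n$ be sufficiently large in terms of $F$. Then*
$$H_c^{2n-i}(Y,\mathcal V)=0\qquad\text{for}\quad4i\le\lfloor n/(5d)\rfloor-2.$$

Varieties of ordered roots were used for arithmetic sums by Hast and Matei [HM] and by Sawin [Sa]. The plan of combining a vanishing theorem with Katz's bounds on Betti numbers is that of [Sa]. For complete linear systems on a curve there is a related vanishing theorem of Deligne, see [Dr].

To prove Theorem 2, we use Artin's theorem to restrict a class to a closed subset along which the local cohomology vanishes. This technique is known for hyperplane arrangements, see [Li], [CDO] and [BDS], Remarks 3.4. Here we make pairs of roots collide. By (0.2), a nonzero class has a component which is odd under the exchange of each pair, and every such pair raises the degree of the local cohomology by one.

Section 1 contains the proof of Theorem 2. The Betti numbers are bounded in Section 2, where Theorem 1 and the Corollary are deduced. Section 3 discusses examples and the limits of the result.

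## 1. Vanishing of cohomology

**1.1. Perverse estimates.** In this section we work over $k$ and omit Tate twists. For a sheaf $\mathcal G$ on a scheme of pure dimension $e$, put $\mathcal G^\dagger=\mathbf D(\mathcal G)[-2e]$, where $\mathbf D$ is Verdier duality. Then $\mathcal G^\dagger$ belongs to $D^{\ge0}$ and to ${}^pD^{\ge e}$. The operation $\dagger$ commutes with smooth pull-backs and external products. It is the usual dual for a lisse sheaf on a smooth scheme.

Let $K\in{}^pD^{\ge e}(Z)$, and let $Z'\subset Z$ be closed and locally defined by one equation. Artin's theorem ([BBD], 4.1.2 and 4.1.10) gives
$$K|_{Z'}\in{}^pD^{\ge e-1}(Z').\tag{1.1.1}$$
If moreover $Z$ is proper and $Z\setminus Z'$ is affine, it shows that
$$H^i(Z,K)\to H^i(Z',K)\ \text{ is injective for }i<e.\tag{1.1.2}$$

**1.2. Compactification.** Let $a(t)$ be the leading coefficient of $F$. Let $S\subset\mathbf P^1$ consist of $\infty$, the zeros of $a\cdot\mathrm{disc}_xF$, and the points where some $V_i$ is not lisse. In the henselization at $v\notin S$ we have $F=a\prod_\theta(x-\theta)$, and the branches $\theta$ take distinct values at $v$. Let $C$ be the part over $\mathbf P^1\setminus S$ of the component in (0.2). It is smooth and connected. We write $V$ for the pull-back of $V_1$ to $C$.

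Let $\mathbf P\cong\mathbf P^n$ be the projective space of polynomials $f=\varepsilon t^n+g$ with $\deg g<n$. Thus $\mathbf A^n=\{\varepsilon\ne0\}$. Put
$$\Phi_i(f)=\varepsilon^{\deg_xF_i}F_i(t,f/\varepsilon),\qquad\Phi=\prod_i\Phi_i.$$
For large $n$, we may regard $\Phi_i(f)$ as a binary form of degree $N_i$. It is nonzero for every $f\neq0$. If $\varepsilon=0$, then $\Phi(f)=af^d$.

For $j\in I_1$ we have the map $z_j=(t_j,f(t_j))$ from $Y$ to the closure $\Gamma$ of $\{F_1=0\}$ in $\mathbf P^1\times\mathbf P^1$. Let $\overline Y$ be the closure of $Y$ in $\mathbf P\times(\mathbf P^1)^I\times\Gamma^{I_1}$. On $\overline Y$ the $t_j$ are the roots of the forms $\Phi_i(f)$, and $\Gamma$ is finite over the $t$-line. So $\overline Y\to\mathbf P$ is finite. The open inclusion $Y=\{\varepsilon\ne0\}\hookrightarrow\overline Y$ is denoted by $\iota$.

For $P=(t_P,x_P)\in C$, let $H_P\subset\mathbf P$ be the hyperplane $f(t_P)=\varepsilon x_P$. As sets,
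$$\overline Y\times_{\mathbf P}H_P=\bigcup_{j\in I_1}\{z_j=P\}.\tag{1.2.1}$$
This is clear on $Y$, and the inclusion $\supset$ follows from the relation $f(t_j)=\varepsilon\,x(z_j)$. The left side has pure dimension $n-1$, and its part over $\varepsilon=0$ has dimension at most $n-2$. It is therefore the closure of its intersection with $Y$, which gives the other inclusion.

Fix a point $f\in\mathbf P$, and put $e_v=\mathrm{ord}_v\Phi(f)$. Call $v\in\mathbf P^1$ *special* for $f$ in either of two cases:

- $v\in S$ and $e_v>0$;
- $v\notin S$ and $\mathrm{ord}_v(f-\varepsilon\theta)\ge2$ for some branch $\theta$.

Set $D=\lfloor n/(5d)\rfloor$.

**Lemma 1.3.** *For large $n$, there is a linear subspace $\Pi\subset\mathbf P$ of dimension $D$ such that every $f\in\Pi$ satisfies*
$$\sum_{v\text{ special}}2e_v\le n.\tag{1.3.1}$$

*Proof.* Normalize $f$ so that $\varepsilon\in\{0,1\}$. For $v\notin S$, put $o_v=\max_\theta\mathrm{ord}_v(f-\varepsilon\theta)$. For $v\in S$, let $o_v\ge0$ be the least integer with $e_v\le do_v+\mathrm{ord}_va$, where $\mathrm{ord}_\infty a=0$. This inequality then holds for all $v$.

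Given $v$, $\varepsilon$ and $o\le o_v$, there are at most $d$ possibilities for the form $f$ modulo the $o$-th power of a local parameter at $v$. This is immediate if $v\notin S$ or $\varepsilon=0$. In the remaining case, with $o\geq1$, some root $\theta$ of $F$ in an algebraic closure of the local field satisfies $\mathrm{ord}_v(f-\theta)>o-1$. This root determines $f$ to the required order.

Suppose that the sum of the $o_v$ over the special points is at least $2D+4$. Lowering them in steps of $1$ or $2$, we find integers $0\le o'_v\le o_v$ with sum $2D+3$ or $2D+4$, such that $o'_v\ne1$ for $v\notin S$. The corresponding congruences are $\sum o'_v$ independent conditions on the $n+1$ coefficients of $f$. At most $\frac12\sum o'_v$ of the points involved can move. Hence such $f$ lie in a set of dimension at most $n-D-1$, which a general $\Pi$ avoids.

On $\Pi$, the left side of (1.3.1) is then at most $2d(2D+3)+2\deg a$. This is at most $n$ for large $n$. ∎

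**1.4. Markings.** A *marking* $\mathfrak m$ consists of

- a subset $J\subset I_1$ and points $P_j\in C$ for $j\in J$;
- $s\ge0$ disjoint pairs $\{j_\nu,j'_\nu\}\subset J$ with $P_{j_\nu}=P_{j'_\nu}$, such that the $s$ points $v_\nu=t(P_{j_\nu})$ are distinct.

Set
$$Z_{\mathfrak m}=\{y\in\overline Y\times_{\mathbf P}\Pi\mid z_j(y)=P_j\ \ (\forall j\in J)\}.$$
Let $\mathcal V_J$ be the tensor product defining $\mathcal V$ with the factors indexed by $J$ omitted, and put $K_J=R\iota_*\mathcal V_J^\dagger$. Since $K_J\in{}^pD^{\ge n}$, (1.1.1) gives
$$K_J|_{Z_{\mathfrak m}}\in{}^pD^{\ge D-|J|}.\tag{1.4.1}$$
For $j\in I_1\setminus J$, the projection formula gives
$$K_J=z_j^*V^\vee\otimes K_{J\cup\{j\}}\quad\text{on }z_j^{-1}(C).\tag{1.4.2}$$

The transpositions $\tau_\nu=(j_\nu\,j'_\nu)$ act on $(\overline Y,K_J)$ and fix $Z_{\mathfrak m}$ pointwise. The *odd part* of a representation of these commuting involutions is the part on which all of them act by $-1$. We define $H^i(\mathfrak m)$ to be the odd part of $H^i(Z_{\mathfrak m},K_J)$.

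**Proposition 1.5.** *We have $H^i(\mathfrak m)=0$ for $i<s$.*

*Proof.* It is enough to show that the odd part of every stalk of $K_J$ on $Z_{\mathfrak m}$ lies in degrees $\ge s$. We may compute the stalks after the smooth pull-back to the cone over $\mathbf P$, which has coordinates $(g,\varepsilon)$. Let $(g_0,\varepsilon_0)$ lie over a point of $\Pi$, and let $T$ be the henselization of the cone there. A superscript $\circ$ denotes the locus $\varepsilon\ne0$.

*Step 1: separation of the roots.* For $v\in S$, let $G_{v,i}$ be the Weierstrass polynomial of $\Phi_i$ at $v$, with coefficients in $\mathcal O(T)$. For $v\notin S$, let $G_{v,\theta}$ be that of $f-\varepsilon\theta$. The $G_{v,\theta}$ are pairwise coprime over $T^\circ$, because the differences $\varepsilon(\theta-\theta')$ are units there.

So $Y\times_{\mathbf P}T$ is a disjoint union of pieces, one for each way of distributing the indices $j$ among these polynomials. Each piece is a fiber product of schemes of ordered roots. The factors at non-special points are trivial, and they contribute constant factors to $\mathcal V_J$.

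The stalks in question are direct summands of the cohomology of $\mathcal V_J^\dagger$ on the union of certain pieces, namely those for which $j_\nu,j'_\nu$ are both assigned to the branch through $P_{j_\nu}$, for every $\nu$. Each such piece is stable under the $\tau_\nu$. Fix one. It is $X^\circ$, where
$$X=\prod_{v\text{ special}}X_v\qquad(\text{fiber product over }T),$$
and $X_v$ is the finite flat $T$-scheme which orders the roots of each $G_{v,i}$, or of each $G_{v,\theta}$. The transposition $\tau_\nu$ acts only on the factor $X_{v_\nu}$.

*Step 2: independence of the factors.* Let $v$ be special. Put $e=e_v$, and let $u$ be the local parameter $t-v$ or $1/t$. Express $g$, as a form of degree $n-1$, in terms of $u$. Each $\Phi_i$ is then a polynomial in $u$, $g(u)$ and $\varepsilon$.

Let $G$ be the Weierstrass polynomial of $\Phi$ at $v$, and write $g=QG^2+\bar g_v$ with $\deg\bar g_v<2e$. Replacing $g$ by $\bar g_v$ changes $\Phi_i$ and $f-\varepsilon\theta$ by multiples of $G^2$, so it does not change their Weierstrass polynomials. Thus $X_v$ and its factor of $\mathcal V_J$ are pulled back, by $(\bar g_v,\varepsilon)$, from the analogous objects $Y_v$ and $\mathcal V_v$ over a henselization $T_v$ of $\mathbf A^{2e}\times\mathbf A^1$.

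For a tangent vector $\dot g$ at the closed point with $\dot\varepsilon=0$, we have
$$\dot{\bar g}_v\equiv\dot g-2u^eQ\dot G\pmod{u^{2e}}.$$
Moreover $\dot G=0$ whenever $u^e$ divides $\dot g$. So $\dot{\bar g}_v$ is obtained from $\dot g\bmod u^{2e}$ by an invertible triangular transformation. By (1.3.1), these jets of $\dot g$ can be prescribed independently at all the special points. Hence the map
$$((\bar g_v)_v,\varepsilon):T\to\Bigl(\prod_v\mathbf A^{2e_v}\Bigr)\times\mathbf A^1$$
is essentially smooth.

Let $\bar\eta$ be a geometric generic point of the henselization of the $\varepsilon$-line at $\varepsilon_0$. Nearby cycles commute with smooth pull-backs, and with external products by a theorem of Gabber ([Il2], Th. 4.7). Up to a constant factor we obtain
$$R\Gamma(X_{\bar\eta},\mathcal V_J^\dagger)=\bigotimes_vR\Gamma(Y_{v,\bar\eta},\mathcal V_v^\dagger).\tag{1.5.1}$$
All the factors lie in degrees $\ge0$.

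*Step 3: one degree from each pair.* Let $v=v_\nu$, and let $\theta_0$ be the branch through $P_{j_\nu}$. With $\varepsilon$ fixed, the differential of the map $\bar g_v\mapsto G_{v,\theta}$ is reduction modulo $G_{v,\theta}$ followed by multiplication by a unit. It is therefore surjective. By the Chinese remainder theorem, the differential of $\bar g_v\mapsto(G_{v,\theta})_\theta$ is surjective over $T_v^\circ$. Consequently $Y_v^\circ$ is essentially smooth over the $\varepsilon$-line. The scheme $Y'$ which orders only the roots of $G_{v,\theta_0}$ is essentially smooth over that line everywhere.

Since $\mathcal V_v$ is constant, $H^0(Y_{v,\bar\eta},\mathcal V_v^\dagger)$ consists of locally constant functions. The transposition $\tau_\nu$ acts trivially on their values, because $j_\nu,j'_\nu\in J$.

The scheme $Y'$ is strictly local, so $Y'_{\bar\eta}$ is connected by local acyclicity. It contains points with $t_{j_\nu}=t_{j'_\nu}$, because this diagonal passes through the closed point and is also essentially smooth over the $\varepsilon$-line. The map $Y_v\to Y'$ is finite and flat, so every connected component of $Y_{v,\bar\eta}$ maps onto $Y'_{\bar\eta}$. Every component therefore contains a fixed point of $\tau_\nu$, and is stable under $\tau_\nu$.

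Thus the part of $R\Gamma(Y_{v,\bar\eta},\mathcal V_v^\dagger)$ on which $\tau_\nu=-1$ lies in degrees $\ge1$. The odd part of (1.5.1) then lies in degrees $\ge s$.

If $\varepsilon_0=0$, then $R\Gamma(X^\circ,\mathcal V_J^\dagger)$ is the cohomology of the inertia group with values in (1.5.1). If $\varepsilon_0\ne0$, it equals (1.5.1), since scaling on the cone trivializes the family over the $\varepsilon$-line. In both cases its odd part lies in degrees $\ge s$. ∎

**Lemma 1.6.** *Let $E$ be a finite-dimensional $\overline{\mathbf Q}_\ell$-representation of a group $G$, with no quotient of dimension $1$. Then the symmetric tensors generate $E\otimes E$ as a representation of $G\times G$, and so do the alternating tensors.*

*Proof.* Otherwise there is a nonzero bilinear form on $E$ with $\langle gx,hy\rangle=\pm\langle gy,hx\rangle$ for all $g,h\in G$, the sign being fixed. This form is symmetric or alternating, and $\langle gx,y\rangle=\langle x,gy\rangle$. Hence
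$$\langle ghx,y\rangle=\langle x,hgy\rangle=\langle hgx,y\rangle.$$
So the radical of the form is stable, and $G$ acts on the nonzero quotient by commuting operators. That quotient has in turn a quotient of dimension $1$, a contradiction. ∎

**1.7. Proof of Theorem 2.** We show that, for every marking and every $i\ge0$,
$$H^i(\mathfrak m)=0\quad\text{if}\quad w:=|J|+4i-2s\le D-2.\tag{1.7.1}$$
This is sufficient. Indeed, $H_c^{2n-i}(Y,\mathcal V)$ is dual to $H^i(\overline Y,K_\emptyset)$. For $i<D$, the latter injects into the group $H^i(\mathfrak m)$ of the empty marking, by (1.1.1–2).

We prove (1.7.1) by induction on $i-s$. The case $i<s$ is Proposition 1.5. Assume $i\ge s$, so that $i+|J|\le D-2$. Let $\alpha\in H^i(\mathfrak m)$, and put $Z=Z_{\mathfrak m}$.

*Step 1: restriction to general points is injective.* Take $P\in C$ different from the marked points. By (1.4.1), (1.1.2) and (1.2.1), $H^i(Z,K_J)$ injects into the cohomology of the union of the closed sets
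$$Z_j=Z\cap\{z_j=P\}\qquad(j\in I_1\setminus J).$$
Consider the Mayer–Vietoris spectral sequence of this covering. It filters the kernel of the restriction from the union to $\bigsqcup_jZ_j$ by subquotients of sums of groups
$$H^{i-b+1}(Z_{j_1}\cap\dots\cap Z_{j_b},K_J)\qquad(b\ge2).$$
By (1.4.2), the odd part of such a group is $(V_P^\vee)^{\otimes b}\otimes H^{i-b+1}(\mathfrak m')$, where $\mathfrak m'$ has $b$ more marked indices and the same pairs. The number $w$ has become $w+4-3b\le w$, and $i-s$ has decreased. So these odd parts vanish by induction.

Repeat the argument on each $Z_j$ with a further point $P'\in C$, different from $P$ and from the marked points. This is permitted since $i<D-|J|-1$, and since $w$ now becomes $w+5-3b\le w$. We conclude that $\alpha=0$ if its restrictions to all the sets
$$Z\cap\{z_j=P,\ z_{j'}=P'\}\qquad(j\ne j'\text{ in }I_1\setminus J)\tag{1.7.2}$$
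vanish.

*Step 2: restriction to general points is zero.* Fix $j\neq j'$ in $I_1\setminus J$, and put $J'=J\cup\{j,j'\}$ and $\tau=(j\,j')$. Consider the proper map $(z_j,z_{j'}):Z\to\Gamma^2$. Let $\mathcal R$ be the odd part of the $i$-th direct image of $K_{J'}|_Z$, restricted to $C^2$. By (1.4.2), $\alpha$ defines a morphism
$$\varphi:V\boxtimes V\to\mathcal R.$$
By proper base change, its stalk at $(P,P')$ is the restriction of $\alpha$ to (1.7.2).

We claim that $\varphi$ vanishes generically. The involution $\tau$ acts on $H^i(\mathfrak m)$, so for this claim we may assume $\tau\alpha=\pm\alpha$.

Choose $Q\in C$ with $t(Q)\ne v_1,\dots,v_s$. Mark both $j$ and $j'$ at $Q$, and declare them a new pair. This leaves $w$ unchanged and lowers $i-s$. By induction, $\tau$ acts trivially on $\mathcal R_{(Q,Q)}$. On the other hand, $\tau$ exchanges the factors of $V_Q\otimes V_Q$. Hence $\varphi_{(Q,Q)}$ kills either all alternating tensors or all symmetric tensors.

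Since $V\boxtimes V$ is lisse, specialization identifies its stalk at $(Q,Q)$ with a geometric generic stalk. The generic kernel of $\varphi$ then contains the same tensors. This kernel is stable under the Galois group of the function field of $C^2$, which maps onto $\pi_1(C)\times\pi_1(C)$. By (0.2) and Lemma 1.6, it is the whole stalk. This proves the claim.

Thus, for a general $(P,P')$, all the restrictions of $\alpha$ to (1.7.2) vanish. By Step 1, $\alpha=0$. This proves (1.7.1) and Theorem 2. ∎

## 2. Betti numbers and the sums

**2.1. Trace functions.** Identify $\mathbf A^e$ with the space of monic polynomials of degree $e$, and let $\rho:\mathbf A^e\to\mathbf A^e$ send $(t_j)$ to $\prod(t-t_j)$. For a sheaf $V$ on $\mathbf A^1$, put
$$V^{(e)}=(\rho_*V^{\boxtimes e})^{\mathfrak S_e}.$$
Its stalk at $\prod_v(t-v)^{e_v}$ is $\bigotimes_v\mathrm{Sym}^{e_v}V_v$, and its trace function is $\lambda_V$.

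Let $\mathcal E^{b,e}$ be the part of $\rho_*\overline{\mathbf Q}_\ell$ on which $\mathfrak S_b\times\mathfrak S_{e-b}$ acts by $\mathrm{sgn}\boxtimes1$. It is the direct image with compact supports of the sign sheaf of $E$, from the space of factorizations $A=EE_1$ with $E$ squarefree of degree $b$. Its trace function is
$$A\mapsto(-1)^b\sum_{E\mid A,\ \deg E=b}\mu(E).$$
The case $b=e$ gives $\mu$, and $\Lambda(A)=-\sum_{E\mid A}\mu(E)\deg E$.

Let $A_i:\mathbf A^n\to\mathbf A^{N_i}$ be the map $f\mapsto c_i^{-1}F_i(t,f)$. It follows that $S_n$ is a linear combination of the trace sums of the sheaves
$$\mathcal F=\bigotimes_iA_i^*\mathcal F_i,\qquad\mathcal F_i=V_i^{(N_i)}\ \text{ or }\ \mathcal E^{b_i,N_i}.\tag{2.1.1}$$
The absolute values of the coefficients add up to at most $N^{2d}$. Each $\mathcal F$ is a direct summand of the direct image of $\mathcal V$ under $Y\to\mathbf A^n$. We call the index $i$ *symmetric* or *exterior* according to the two cases in (2.1.1).

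**2.2. Three known results.** We again work over $k$. Write $\beta(X,\mathcal G)=\sum_i\dim H_c^i(X,\mathcal G)$, and let $\mathcal L_\psi$ be a nontrivial Artin–Schreier sheaf.

(a) (Katz, [Ka2], Th. 12.) Let $W\subset\mathbf A^M$ be defined by at most $M$ equations of degree at most $c$, and let $h$ be a linear function. Then $\beta(W,h^*\mathcal L_\psi)\le\kappa^M$, where $\kappa$ depends only on $c$.

(b) (Deligne's weak Lefschetz theorem, see the appendix of [Ka1].) Assume $\mathcal G[e]$ is perverse on $\mathbf A^e$, and let $L$ be a general affine hyperplane. Then $\mathcal G|_L[e-1]$ is perverse, and the Gysin map $H_c^{i-2}(L,\mathcal G)\to H_c^i(\mathbf A^e,\mathcal G)$ is onto for $i>e$. Since $H_c^i(\mathbf A^e,\mathcal G)=0$ for $i<e$, this implies
$$\beta(\mathbf A^e,\mathcal G)\le|\chi_c(\mathbf A^e,\mathcal G)|+2\beta(L,\mathcal G).\tag{2.2.1}$$

(c) (Deligne, see [Il1], §2.) Let $X'\to X$ be an étale torsor under a finite group $G$, and suppose $X'$ maps equivariantly to a proper $G$-variety. Consider two lisse $\ell$-adic sheaves on $X$ whose reductions modulo $\ell$ come from representations of $G$. Assume their Brauer characters agree at every element of $p$-power order which has a fixed point on the proper variety. Then the two sheaves have the same $\chi_c$.

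The statement (c) is usually given for a normal compactification. One reduces to that case by stratifying $X$ and choosing a compactification of $X'$ which maps to the given proper variety.

**Proposition 2.3.** *For large $n$, the sheaves* (2.1.1) *satisfy $\beta(\mathbf A^n,\mathcal F)\le B_0^n$, where $B_0$ depends only on the data stated in Theorem 1.*

*Proof.* We take $n$ so large that $N\le2dn$. Any factor which is polynomial in $n$ may be absorbed in $2^n$.

*Step 1: removal of the singular points.* Let $U=\mathbf A^1\setminus S_0$ be the locus where all the $V_i$ are lisse. For $v\in S_0$, the condition $\mathrm{ord}_vF_i(t,x)\ge e$ defines at most $d$ disjoint discs in an algebraic closure of the local field. Hence it defines at most $d$ disjoint affine subspaces of $\mathbf A^n$.

Stratify $\mathbf A^n$ by the numbers $\mathrm{ord}_vA_i$, for $v\in S_0$ and $i$ symmetric. We get polynomially many pieces, each of which is the complement of a hypersurface in an affine subspace $L$. On $L$, divide each symmetric $A_i$ by its fixed factor at $S_0$, and keep the notation $A_i$. Also replace $V_i$ by the extension by zero of $V_i|_U$. On the piece, this changes $\mathcal F$ only by a constant tensor factor of dimension at most $r^N$. So it is enough to bound $\beta(L,\mathcal F)$ in this new situation.

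*Step 2: reduction to Euler characteristics.* For each symmetric $i$, let $X_i\to U$ be the Galois covering, with group $G_i$, defined by a reduction of $V_i$ modulo $\ell$. Choose $\overline{\mathbf Q}_\ell$-representations $W_i$ and $W'_i$ of $G_i$ such that the reductions of $V_i\oplus W_i$ and $W'_i$ have the same Brauer character on every wild inertia group. This is possible because the decomposition map is surjective ([Ser], Th. 33). If $V_i$ is tame, we take $W_i=0$, and we take $W'_i$ trivial of the same rank as $V_i$.

Let $\mathcal G$ and $\mathcal G'$ be formed like $\mathcal F$, using $V_i\oplus W_i$ and $W'_i$ respectively. Then $\mathcal F$ is a direct summand of $\mathcal G$.

The scheme of ordered roots over $L$ is a complete intersection and is finite over $L$. By (1.1.1), a lisse sheaf on an open subset of it is perverse after a shift by $\dim L$. Finite direct images preserve perversity, and so does extension by zero from the complement of a hypersurface. Therefore $\mathcal G[\dim L]$ is perverse. Iterating (2.2.1), we get
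$$\beta(L,\mathcal F)\le2^{n+1}\max_{L'}|\chi_c(L',\mathcal G)|,\tag{2.3.1}$$
where $L'$ runs over the affine subspaces of $L$.

*Step 3: replacement of $\mathcal G$ by $\mathcal G'$.* Stratify $L'$ by the multiplicities of the roots of the $A_i$. We may discard the locus where a symmetric $A_i$ has a root in $S_0$, since both sheaves vanish there. On each stratum, order the distinct roots of each multiplicity and lift them to $X_i$. For exterior $i$, take $X_i=\mathbf A^1$. After a radicial base change, this gives a torsor under a product of wreath products $G_i\wr\mathfrak S_b$. It maps equivariantly to a product of the smooth completions of the $X_i$.

Consider an element of $p$-power order with a fixed point on that product. Each of its cycle products has $p$-power order and fixes a point of a completed curve, so it lies in a wild inertia group. The Brauer trace of the element on a tensor product of symmetric powers is the product of the traces of its cycle products on those powers. Hence the traces for $\mathcal G$ and $\mathcal G'$ agree. By 2.2(c),
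$$\chi_c(L',\mathcal G)=\chi_c(L',\mathcal G').\tag{2.3.2}$$

*Step 4: equations of bounded degree.* Fix a symmetric index $i$. The ring $\mathrm{Sym}^\bullet W'_i$ is a finite free module over a polynomial ring generated by homogeneous invariants $\xi_1,\dots,\xi_c$. Thus, as graded representations,
$$\mathrm{Sym}^\bullet W'_i\cong\overline{\mathbf Q}_\ell[\xi_1,\dots,\xi_c]\otimes\bigoplus_{j=0}^{c'}H_j,\qquad H_0=\overline{\mathbf Q}_\ell.\tag{2.3.3}$$
Consider the factorizations into monic polynomials
$$A_i=\prod_{h=1}^cB_h^{\deg\xi_h}\prod_{j=1}^{c'}E_j^j,\tag{2.3.4}$$
with $\prod E_j$ squarefree and all roots in $U$. There are polynomially many choices for the degrees. On the variety of these factorizations, take the sheaf $\boxtimes_jH_j^{(\deg E_j)}$. By (2.3.3), its direct image with compact supports is isomorphic, on every multiplicity stratum, to the $i$-th factor of $\mathcal G'$. So it may replace that factor in the computation of $\chi_c$.

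Each $H_j$ is a direct summand of the direct image of the constant sheaf from a fixed finite étale covering $X'_i\to U$. Accordingly, we add to the data (2.3.4) a section of $X'_i$ over each $\operatorname{Spec}k[t]/(E_j)$. The sheaf above is a direct summand of the direct image of the constant sheaf from the resulting variety.

In the tame case $c\le r$, $c'=0$, and all the $\xi_h$ have degree $1$. Then (2.3.4) reduces to $A_i=B_1\cdots B_c$, and no covering is needed.

For an exterior index $i$, consider the factorizations $A_i=EE_1$ with $E$ squarefree of degree $b=b_i$. Add to them a unit $y$ of $k[t]/(E)$, represented by a polynomial of degree less than $b$. The coefficient $h$ of $t^{b-1}$ in $y$ equals $\sum_{E(v)=0}y(v)/E'(v)$. With the roots of $E$ ordered, the fiber is therefore $\mathbf G_m^b$, and $h$ is the sum of the coordinates. The only nonzero group $H_c^*(\mathbf G_m,\mathcal L_\psi)$ is $H^1_c$, of dimension $1$. By the Künneth formula, the direct image with compact supports of $h^*\mathcal L_\psi$ is the sign sheaf, placed in degree $b$.

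All these data, together with $f\in L'$, are described by $O(n)$ variables and $O(n)$ equations of bounded degree. Indeed:

- An identity of polynomials in $t$ is imposed coefficient by coefficient.
- A congruence modulo $E$ is written as an identity by introducing the quotient.
- Invertibility modulo $E$ is expressed by introducing the inverse. This also expresses squarefreeness.
- The conditions $A_i(v)\ne0$ for $v\in S_0$ need one variable each.

The auxiliary variables are uniquely determined. The bounds depend only on $d$ and on the choices in Steps 2 and 4. In the tame case they depend only on $d$ and $r$.

By 2.2(a), $|\chi_c(L',\mathcal G')|$ is now at most exponential in $n$, uniformly in $L'$. Together with (2.3.1–2), this proves the proposition. ∎

**2.4. Proof of Theorem 1.** The stalks of an admissible sheaf have weights $\le0$ by [De], 1.8.1. So the sheaves (2.1.1) have weights $\le0$, and $H_c^j(\mathbf A^n_k,\mathcal F)$ has weights $\le j$ by [De], 3.3. This group is a direct summand of $H_c^j(Y,\mathcal V)$. By Theorem 2, it vanishes for $j\ge2n-(D-2)/4$. The trace formula and Proposition 2.3 give
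$$|S_n|\le N^{2d}B_0^n\,q^{n-(D-2)/8}.$$
For large $n$ we have $(D-2)/8\ge n/(41d)$ and $N^{2d}\le2^n$. Theorem 1 follows with $B=2B_0$. ∎

**2.5. Proof of the Corollary.** It remains only to verify (0.2). The generic stalk of $V_\pi$ is an irreducible Galois representation. Hence it is semisimple for the geometric Galois group and for all its open subgroups.

In case (i), the component is the $t$-line. If (0.2) fails, Clifford theory shows that $V_\pi$ is geometrically a sum of characters. It is then induced from one isotypic component, whose stabilizer is the Galois group of a constant field extension. This stabilizer acts irreducibly on the component, through scalars and the powers of one Frobenius element. The component therefore has dimension $1$, which is the excluded case.

In case (ii), every open subgroup of the geometric Galois group contains a unipotent element with a single Jordan block. A semisimple representation containing such an element is irreducible. So the pull-back of $V_\pi$ to any component is irreducible of rank at least $2$. ∎

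## 3. Examples and Remarks

**Examples 3.1.** (i) Let $E$ be a non-isotrivial elliptic curve over $\mathbf F_q(t)$ with $p\ge5$, and let $\lambda_E$ be the normalized coefficients of its $L$-function. Its sheaf is tame. A place of potentially multiplicative reduction gives (0.2) for every $F_1$, as in 2.5. So there is an absolute constant $q_0$ such that, for $q\ge q_0$ and every such $E$, the sums
$$\sum_{f\in M_n}\lambda_E(f^3+t),\qquad\sum_{f\in M_n}\lambda_E(f)\lambda_E(f+1)\lambda_E(f+t)$$
are $O(q^{(1-1/150)n})$. Large prime fields are included.

(ii) The same argument applies to the symmetric powers of this sheaf. The symmetric square gives a shifted convolution on $GL_3\times GL_3$:
$$\sum_{f\in M_n}\lambda_{\mathrm{Sym}^2E}(f)\,\lambda_{\mathrm{Sym}^2E}(f+h)=O(q^{(1-1/100)n})\qquad(h\ne0,\ q\text{ large}).$$

(iii) Taking $F_2=x$ and $\alpha_2=\Lambda$ restricts the argument to prime powers. For example, for large $q$,
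$$\sum_{f\in M_n}\Lambda(f)\lambda_E(f^2+t)=O(q^{(1-1/150)n}).$$

**Remarks 3.2.** (i) Neither the separability of $F$ nor (0.2) can simply be omitted. For $F_1=F_2=x$ and $V_2$ dual to $V_1$, the sum (0.1) is a Rankin–Selberg sum of size $q^n$. What fails in the proof is the smoothness of $Y_v^\circ$ in Proposition 1.5. If $\lambda_{V_1}$ is a Dirichlet character modulo $t$ and $F_1=tx+1$, then $\lambda_{V_1}(F_1(t,f))=1$ for every $f$.

(ii) Theorem 2 has no restriction on $q$ or on the ramification. The size of $q$ matters only because of the factor $B^n$. We do not obtain a power saving for small $q$, and in the wild case we do not bound $B$ in terms of the rank and the conductor alone. The problems over $\mathbf Z$ are not addressed.
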